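\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{corollary}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\cF}{\mathscr F}
\newcommand{\cG}{\mathscr G}
\newcommand{\cJ}{\mathscr J}
\newcommand{\cK}{\mathscr K}
\newcommand{\cL}{\mathscr L}
\newcommand{\cM}{\mathscr M}
\newcommand{\cN}{\mathscr N}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}

\title[Stability without holomorphic motion]{Ramification current, expanding measures and stable families without holomorphic motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

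\begin{document}

\begin{abstract}
We study how much of the Julia set must move holomorphically when the ramification current of a family of endomorphisms of $\P^k$ converges. There is always a continuous motion of a set which carries every invariant measure on the Julia set with positive Lyapunov exponents. However, for all $k\ge2$ and $d\ge2$, we construct a stable family of degree $d$ whose Julia sets move holomorphically over no open set of parameters. In its original form, the Ma\~n\'e--Sad--Sullivan--Lyubich theorem thus fails in every higher dimension.
\end{abstract}

\maketitle

\section{Introduction and results}

Let $M$ be a connected complex manifold, and let $f(\la,z)=(\la,f_\la(z))$ be a holomorphic self-map of $M\times\P^k$ whose fibre maps are endomorphisms of degree $d\ge2$. We write $C_f$ for the critical set of this family, $\mu_\la$ for the equilibrium measure of $f_\la$, and $J_\la$ for the support of $\mu_\la$, the \emph{Julia set}. The family acts on holomorphic maps $\gamma:M\to\P^k$ by $\cF\gamma(\la):=f_\la(\gamma(\la))$. It preserves the set $\cJ$ of those $\gamma$ for which $\gamma(\la)\in J_\la$ for all $\la$.

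By a \emph{lamination} we mean any subset $\cL\subset\cJ$ whose graphs are pairwise disjoint. Its slices are $\cL_\la:=\{\gamma(\la):\gamma\in\cL\}$. The Julia sets \emph{move holomorphically} if some lamination has slices $J_\la$. When $k=1$, Ma\~n\'e, Sad and Sullivan \cite{MSS} and Lyubich \cite{Ly} proved that this happens locally exactly when the critical orbits form normal families. The motion is then continuous and conjugates the dynamics.

For $k\ge2$, Berteloot, Bianchi and Dupont \cite{BBD} based their theory on a weaker property. A family is \emph{$\mu$-stable} if it has an \emph{equilibrium lamination}: a relatively compact lamination with slices of full $\mu_\la$-measure, which avoids the grand orbit of $C_f$ and on which $\cF$ is $d^k$ to one. Berteloot and Br\'evard related this to post-critical normality through the \emph{ramification current}
\[
R_f:=\sum_{n\ge0}R_{n,f},\qquad R_{n,f}:=d^{-kn}(f^n)_*[f(C_f)].
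\]
Let $\Omega(R_f)$ be the set of points near which the masses of the $R_{n,f}$ are summable.

\begin{theo}[{\cite[Theorem 1.4]{BBr}}]\label{ThBB}
A point $(\la,z)$ lies in $\Omega(R_f)$ if and only if $f$ is $\mu$-stable over a neighbourhood of $\la$.
\end{theo}

The motion so obtained concerns only $\mu_\la$-almost every point, and it has since been enlarged in two directions. Berteloot and Buff \cite{BBu} showed that all repelling cycles in $J_\la$ move holomorphically, and Bianchi, Ji and Xie \cite{BJX} derived this from the mere existence of an equilibrium web. Bianchi and Rakhimov \cite{BR} built a lamination carrying all ergodic measures of entropy larger than $(k-1)\log d$. For an \emph{expanding measure}, by which we mean an ergodic invariant probability measure on $J_\la$ with positive Lyapunov exponents, they obtained a local motion, provided that the measure does not charge the post-critical set.

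Our first result removes these two restrictions, and weakens the summability assumption of Theorem \ref{ThBB}.

\begin{theo}\label{ThA}
Let $M$ be simply connected. Assume that $M$ is covered by the projections of open sets $U\subset M\times\P^k$ such that $\liminf_n\|R_{n,f}\|_U=0$. Then $f$ is $\mu$-stable, and there is a lamination $\cL$ with $\cF(\cL)\subset\cL$ such that, for all $\la,\la'\in M$:
\begin{itemize}
\item[1)] the holonomy $\cL_\la\to\cL_{\la'}$ is a homeomorphism conjugating $f_\la$ to $f_{\la'}$;
\item[2)] every expanding measure of $f_\la$ gives full mass to $\cL_\la$, and the holonomy sends it to an expanding measure of $f_{\la'}$.
\end{itemize}
\end{theo}

The next consequence answers a question raised by Astorg and Bianchi \cite{AB}, who settled it for polynomial skew products.

\begin{corollary}\label{CorHyp}
In a $\mu$-stable family, if one map is uniformly expanding on its Julia set, then all of them are.
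\end{corollary}

One would like to have $\cL_\la=J_\la$ in Theorem \ref{ThA}, as in dimension one. The possibility that the motion branches is pointed out in \cite{BR,BJX}, and in \cite{DL,BeD} for H\'enon maps, but we know of no earlier example. Our main result is that this strengthening is false in every higher dimension and every degree.

\begin{theo}\label{ThB}
For all $k\ge2$ and $d\ge2$, there is a holomorphic family $f$ of degree $d$ endomorphisms of $\P^k$, parametrized by a disc $M$, such that:
\begin{itemize}
\item[1)] $R_f$ vanishes on $M\times V$ for some non-empty open set $V\subset\P^k$, so that $f$ is $\mu$-stable, and no $J_\la$ contains a critical point;
\item[2)] the Julia sets move holomorphically over no non-empty open subset of $M$;
\item[3)] for each $\la$, there are at most countably many $\la'$ such that $f_{\la'}|_{J_{\la'}}$ is topologically conjugate to $f_\la|_{J_\la}$.
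\end{itemize}
\end{theo}

Assertion 2) excludes even motions which are discontinuous or do not commute with the dynamics. Our family is a special holomorphic curve in the space of all endomorphisms. We do not decide whether the same phenomenon can occur on an open subset of that space, or of an algebraic family.

\medskip
\noindent{\bf Notations.} The space $\mathcal O(M,\P^k)$ of holomorphic maps carries the topology of local uniform convergence, and $p_\la(\gamma):=\gamma(\la)$. The projection onto $M$ is $\pi_M$, and $\|T\|_U$ is the mass of $T$ on $U$. The sum of the Lyapunov exponents of $\mu_\la$ is $L(\la)$. The post-critical set is $\bigcup_{n\ge1}f^n(C_f)$.

\section{The role of Theorems \ref{ThA} and \ref{ThB} in the stability theory}

In this section we recall the tools we need and reduce our results to two lemmas.

The set $J_\la$ is totally invariant. The measure $\mu_\la$ is expanding, does not charge pluripolar sets, and is the limit of $d^{-kn}(f_\la^n)^*\delta_a$ for every point $a$ which is not post-critical \cite{BD1,BD2,DS}.

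An \emph{equilibrium web} is a compactly supported $\cF$-invariant probability measure $\cM$ on $\mathcal O(M,\P^k)$ such that $p_{\la*}\cM=\mu_\la$ for all $\la$. Its support $\cK$ satisfies $\cF(\cK)\subset\cK$ and $p_\la(\cK)=J_\la$. The web is \emph{acritical} if almost every graph avoids the grand orbit of $C_f$. We shall use the two following results.

\begin{theo}[{\cite{BBD,BBr,BBu}, see \cite[Theorem 1.2]{BJX}}]\label{ThEq}
A family is $\mu$-stable if and only if it has an acritical equilibrium web. If $M$ is simply connected, this is also equivalent to the pluriharmonicity of $L$, and to $\pi_M(\Omega(R_f))=M$.
\end{theo}

\begin{proposition}[{\cite[Proposition 3.1]{BJX}}]\label{PropU}
Let $\cK\subset\mathcal O(M,\P^k)$ be compact, with $\cF(\cK)\subset\cK$. If $\sup_n\|D_xf_\la^n(v)\|=+\infty$ for every non-zero $v\in T_x\P^k$, then at most one $\gamma\in\cK$ satisfies $\gamma(\la)=x$.
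\end{proposition}

The weaker hypothesis of Theorem \ref{ThA} is handled by a standard potential-theoretic computation, which refines the mass estimate of \cite[Lemma 3.13]{BBD}. Here $[C_f]$ is counted with multiplicities.

\begin{proposition}\label{PropC}
In any family, $d^{-kn}(f^n)_*[C_f]$ converges to $\pi_M^*dd^cL$.
\end{proposition}

\begin{proof}
The statement is local in $\la$, so we may choose homogeneous lifts $F_\la$, with Green functions $G_\la$. Let $T=\omega_{\P^k}+dd^cg$ be the corresponding Green current on $M\times\P^k$. The function $g$ is continuous and $f^*T=d\cdot T$, hence $f_*T=d^{k-1}T$. Put $\kappa:=(k+1)(d-1)$. The function $\psi:=\log|\det DF|-\kappa G$ descends to $M\times\P^k$. It satisfies $dd^c\psi=[C_f]-\kappa T$ and $\int\psi\,d\mu_\la=L(\la)+\log d$, see \cite{BaB}. Thus $\psi_n:=d^{-kn}(f^n)_*\psi$ has the same $\mu_\la$-integrals as $\psi$, and
\[
dd^c\psi_n=d^{-kn}(f^n)_*[C_f]-\kappa d^{-n}T .
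\]
For fixed $\la$, the function $\kappa^{-1}d^n(\psi_n-L-\log d)+g$ is $\omega_{\P^k}$-plurisubharmonic, with bounded $\mu_\la$-integral. As $\mu_\la=(\omega_{\P^k}+dd^c_zg)^k$, the Chern--Levine--Nirenberg inequality bounds this function in $L^1(\P^k)$, uniformly in $n$ and locally uniformly in $\la$. So $\psi_n\to L+\log d$ in $L^1_{loc}$.
\end{proof}

Let $\cK$ be the support of an acritical equilibrium web $\cM$. For $\gamma\in\cK$ we set
\[
a_n(\gamma,\la):=\log\big\|(D_{\gamma(\la)}f_\la^n)^{-1}\big\|\in(-\infty,+\infty],
\]
and we define
\begin{equation}\label{DefL}
\cL:=\{\gamma\in\cK:\ a_n(\gamma,\cdot)\to-\infty\text{ locally uniformly on }M\}.
\end{equation}
The first key lemma is proved in Section \ref{S3}.

\begin{lemma}\label{KeyA}
Let $\cN$ be an ergodic $\cF$-invariant probability measure on $\cK$. If $p_{\la_0*}\cN$ is expanding for some $\la_0$, then $p_{\la*}\cN$ is expanding for all $\la$, and $\cN(\cL)=1$.
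\end{lemma}

\begin{proof}[Proof of Theorem \ref{ThA}]
We have $f_*[C_f]\le C[f(C_f)]$ for a constant $C=C(k,d)$. Proposition \ref{PropC} then shows that $\pi_M^*dd^cL$ vanishes on each of the sets $U$. So $L$ is pluriharmonic, and Theorem \ref{ThEq} gives $\mu$-stability and an acritical web.

Define $\cL$ by \eqref{DefL}. The chain rule gives $\cF(\cL)\subset\cL$. By Proposition \ref{PropU}, the graph of an element of $\cL$ meets the graph of no other element of $\cK$. Hence $\cL$ is a lamination. Since $\cK$ is compact, the same uniqueness makes $p_\la^{-1}:\cL_\la\to\cL$ continuous, which proves 1). The map $p_\la:\cK\to J_\la$ is a continuous surjective semi-conjugacy between compact metric spaces, so every ergodic measure on $J_\la$ lifts to an ergodic measure on $\cK$. Thus 2) follows from Lemma \ref{KeyA}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorHyp}]
Suppose that $f_{\la_0}$ is uniformly expanding on $J_{\la_0}$, and fix $\la$. No graph of $\cK$ meets $C_f$ above $\la_0$, so none meets $C_f$ at all (see Step 1 in Section \ref{S3}). Therefore $a_n(\cdot,\la)$ is a subadditive sequence of continuous functions on $\cK$. By Lemma \ref{KeyA}, $\inf_n\frac1n\int a_n(\cdot,\la)\,d\cN<0$ for every ergodic $\cN$. By the semi-uniform subadditive ergodic theorem \cite{Sc,SS}, this implies that $a_n(\cdot,\la)<0$ on all of $\cK$ for some $n$.
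\end{proof}

The second key lemma is proved in Section \ref{S4}.

\begin{lemma}\label{KeyB}
For all $k,d\ge2$, there are a family $f$ of degree $d$ over a disc $M$, an affine chart containing all the $J_\la$, and a complex line $\ell$ in this chart, such that:
\begin{itemize}
\item[i)] the post-critical set misses $M\times V$ for some non-empty open set $V$, and no $J_\la$ contains a critical point;
\item[ii)] some $\gamma_*\in\cJ$ is a repelling fixed point for all $\la$, and the closure $\cK$ of $\bigcup_n\cF^{-n}(\gamma_*)$ is compact;
\item[iii)] if $\gamma$ is holomorphic on a subdisc of $M$, satisfies $\gamma(\la)\in J_\la$, and takes one value in $\ell$, then it takes all its values in $\ell$;
\item[iv)] for every $\la\in M$, two distinct elements of $\cK$ take the same value at $\la$, and this value lies on the boundary of $J_\la\cap\ell$ in $\ell$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ThB}]
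Assertion 1) follows from i) and Theorem \ref{ThEq}.

2) Suppose that the Julia sets move holomorphically over a disc centred at $\la_0$. By iii), this motion restricts to a holomorphic motion of $J_{\la_0}\cap\ell$ in $\ell\simeq\C$. By S\l odkowski's theorem \cite{Sl}, the latter extends to a continuous holomorphic motion $h_\la$ of $\ell$. Let $x$ be the point given by iv) at $\la_0$, and choose $x_n\to x$ in $\ell\setminus J_{\la_0}$. If $\gamma\in\cK$ satisfies $\gamma(\la_0)=x$, the functions $\gamma(\la)-h_\la(x_n)$ do not vanish, while their limit vanishes at $\la_0$. Hurwitz's theorem gives $\gamma(\la)\equiv h_\la(x)$. So there is only one such $\gamma$, which contradicts iv).

3) Suppose that there are conjugacies $h_\la:J\to J_\la$ from a fixed compact system, for uncountably many $\la$. The space $M\times C(J,\P^k)$ is metrizable and separable, so one of the pairs $(\la,h_\la)$ is a limit of other such pairs. We obtain parameters $\la_n\to\la_0$, with $\la_n\ne\la_0$, and conjugacies $H_n:J_{\la_0}\to J_{\la_n}$ converging uniformly to the identity.

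By i) and ii), there is $r>0$ with the following properties for $\la$ near $\la_0$: the map $f_\la$ is injective on every ball of radius $r$ centred on $J_{\la_0}$, and $\gamma_*(\la)$ is its only fixed point within distance $r$ of $\gamma_*(\la_0)$. For large $n$ and all $\gamma\in\cK$, both $H_n(\gamma(\la_0))$ and $\gamma(\la_n)$ are within distance $r$ of $\gamma(\la_0)$. By induction on $j$, these two points are equal when $\cF^j\gamma=\gamma_*$. By continuity they are equal for all $\gamma\in\cK$. The two elements of $\cK$ given by iv) at $\la_0$ then agree at $\la_n$ for all large $n$. They therefore coincide, a contradiction.
\end{proof}

\section{Proof of Lemma \ref{KeyA}}\label{S3}

We extend to arbitrary measures the unstable manifold argument used for cycles in \cite{BBu,BJX}. Put $\nu_\la:=p_{\la*}\cN$. Since $\cK$ is compact, $M$ is covered by balls on which $f$ has a homogeneous lift $F$ and every $\gamma\in\cK$ has a holomorphic lift $\tilde\gamma$ to $\C^{k+1}$ with $1\le\|\tilde\gamma\|\le2$. We call these balls \emph{small}.

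\medskip
{\it Step 1: Positivity of the exponents is locally uniform.}

The graphs which avoid $C_f$ are dense in $\cK$. By Hurwitz's theorem, each graph of $\cK$ is thus contained in $C_f$ or disjoint from it. In the second case, on a small ball, $\log|\Jac f_\la(\gamma(\la))|$ differs by a uniformly bounded amount from the pluriharmonic function $\log|\det DF_\la(\tilde\gamma(\la))|$, which is bounded above. Moreover $-C\le a_1\le C-\log|\Jac f|$. Harnack's inequality along chains of small balls then gives, for every compact $M'\subset M$,
\[
\sup_{M'}|a_1(\gamma,\cdot)|\le C_{M'}\big(1+\big|\log|\Jac f_{\la_0}(\gamma(\la_0))|\big|\big).
\]
The right-hand side is $\cN$-integrable, because $\nu_{\la_0}$ is expanding. Hence every $\nu_\la$ has finite exponents, and the smallest one is
\[
\chi(\la)=-\inf_n\frac1n\int a_n(\cdot,\la)\,d\cN .
\]
If $\chi(\la)>0$, dominated convergence provides an integer $N$ and a ball $B\Subset M$ around $\la$ such that
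\begin{equation}\label{Neg}
\int\sup_Ba_N(\gamma,\cdot)\,d\cN(\gamma)<0 .
\end{equation}
By Kingman's theorem, $\sup_Ba_n(\gamma,\cdot)\to-\infty$ almost everywhere. It therefore suffices to prove that $\chi(\la_1)>0$ for an arbitrary $\la_1\in M$.

\medskip
{\it Step 2: Many graphs shadow a typical inverse orbit.}

Take $N$ and $B$ as in \eqref{Neg}, with $\la=\la_0$. Replacing $f$ by $f^N$, and $\cN$ by a suitable ergodic component, we may assume that $N=1$. Put $b(\gamma):=\sup_Ba_1(\gamma,\cdot)$ and $\int b\,d\cN=:-3\alpha<0$.

We argue as in \cite{BD1,BBD}. For $\la\in B$, the inverse function theorem gives an inverse branch of $f_\la$ sending $\cF\gamma(\la)$ to $\gamma(\la)$. It is defined on a ball of radius $C^{-1}e^{-2\max(b(\gamma),0)}$, and is $e^{b(\gamma)+\alpha}$-Lipschitz there. Let $(\gamma_{-n})_{n\ge0}$ be a typical inverse orbit for the natural extension of $\cN$. Then $\frac1n\sum_{i=1}^nb(\gamma_{-i})\to-3\alpha$ and $b(\gamma_{-n})=o(n)$. So these branches can be composed on a tube
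\[
\mathcal T=\{(\la,y):\la\in B,\ \dist(y,\gamma_0(\la))<r\},\qquad r>0 .
\]
We get inverse branches $g_n(\la,y)$ of $f_\la^n$, holomorphic on $\mathcal T$, such that
\[
\dist(g_n(\la,y),\gamma_{-n}(\la))\le Ce^{-\alpha n}.
\]

The elements of $\cK$ whose graph over $B$ lies in $\mathcal T$ form a neighbourhood of $\gamma_0$ in $\cK$, which has positive $\cM$-measure. Since $\mu_{\la_0}$ is expanding, Proposition \ref{PropU} shows that $\cM$-almost every $\gamma'$ in this neighbourhood is the only element of $\cK$ through $\gamma'(\la_0)$. For such a $\gamma'$, choose $\gamma'_{-n}\in\cK$ through the point $g_n(\la_0,\gamma'(\la_0))\in J_{\la_0}$. Then $\cF^n\gamma'_{-n}=\gamma'$ by uniqueness. As $f^n$ is locally injective at that point, $\gamma'_{-n}(\la)=g_n(\la,\gamma'(\la))$ near $\la_0$, and hence on $B$. In particular $\cF\gamma'_{-n-1}=\gamma'_{-n}$.

For $\gamma,\gamma'\in\cK$, the function $\log\|\tilde\gamma\wedge\tilde\gamma'\|$ on a small ball is plurisubharmonic, uniformly bounded above, and equal to $\log\dist(\gamma,\gamma')+O(1)$. The two-constants theorem, applied along a chain of small balls from $B$ to $\la_1$, thus gives $\theta>0$ such that
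\begin{equation}\label{Shadow}
\dist(\gamma'_{-n}(\la_1),\gamma_{-n}(\la_1))\le Ce^{-\theta\alpha n}.
\end{equation}

\medskip
{\it Step 3: The unstable set has full dimension.}

We use Pesin's unstable manifold theorem in the following holomorphic form. It is obtained by applying the stable manifold theorem of \cite[\S\S5--6]{Ru} to the local inverse branches; see also \cite{RS}.

\smallskip
\noindent\emph{Let $\nu$ be an ergodic measure of an endomorphism of $\P^k$, with finite exponents, exactly $u$ of which are positive. For almost every inverse orbit $(x_{-n})$, consider the points $y$ having an inverse orbit with $\limsup\frac1n\log\dist(y_{-n},x_{-n})<0$. They form a set $W$ which is contained in a countable union of holomorphic images of $u$-dimensional balls.}
\smallskip

We apply this to $\nu_{\la_1}$ and $x_{-n}=\gamma_{-n}(\la_1)$. By \eqref{Shadow}, we have $\gamma'(\la_1)\in W$ for a set of $\gamma'$ of positive $\cM$-measure. Since $p_{\la_1*}\cM=\mu_{\la_1}$, the set $W$ is not pluripolar. Hence $u=k$, that is $\chi(\la_1)>0$. \qed

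\section{Proof of Lemma \ref{KeyB}}\label{S4}

We treat $k=2$ in five steps, and then pass to higher dimensions.

The maps will be skew products over a map with a Cantor Julia set, with different fibre dynamics over its different pieces, in the spirit of \cite{Jo,DH}. They have a saddle point $(0,0)$ whose unstable manifold passes through a repelling point $(1,\la)$ for every $\la$. Because of this connection, the stable manifold of the saddle contains copies of a projection of the Julia set, and disjoint graphs may have projections which cross. An exact resonance between the multipliers of the two points keeps the critical orbits out of the Julia set. The ratio of the logarithms of such multipliers is the classical modulus of Palis \cite{Pa}. Discontinuities of fibre Julia sets caused by a connection between saddles were studied in \cite{IN}.

\medskip
{\it Step 1: Choice of the parameter disc.}

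Set $c:=1/(d-1)$ and
\[
\phi_1(\la,\eta):=\la-c\eta,\qquad \phi_2(\la,\eta):=\la-c(\eta+\eta^d).
\]
The letter $\xi$ denotes any root of $1+d\xi^{d-1}=0$. Thus $|\xi|<1$ and $\phi_2(\la,\xi)=\la-\xi/d$. The set
\[
\cG:=\{(\la,w)\in\C^2:\ |w|>1\text{ and }|w|^{d^n}\ne|\la|\text{ for all }n\ge0\}
\]
is open, and invariant under $w\mapsto w^d$.

\begin{lemma}\label{L1}
There are discs $M\Subset M_1\Subset\{|\la|>1\}$ and $h>0$ such that:
\begin{itemize}
\item[i)] for $\la\in\overline{M_1}$, we have $(\la,w)\in\cG$ if $w=\la-\xi/d$, and also if $w$ lies in the annulus $A:=\{0.8h\le\log|w|\le1.1h\}$;
\item[ii)] for $\la\in M$, the map $\eta\mapsto(\log|\phi_1|,\log|\phi_2|)$ sends some compact set $Q_\la\subset\C$ homeomorphically onto $[-h,h]^2$;
\item[iii)] there is no holomorphic function $\eta$ on $M_1$ for which both $|\phi_i(\la,\eta(\la))|$ are at most $e^h$ on $M_1$ and at least $e^{-h}$ at some point of $M$.
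\end{itemize}
\end{lemma}

\begin{proof}
For a small $t>0$, put $\eta_0:=(2/c)^{1/d}e^{it}$ and $\la_0:=c\eta_0+e^{idt}$. Then $|\la_0|>1+c$. At $(\la_0,\eta_0)$ we have $\phi_1=-\phi_2=e^{idt}$ and
\[
\frac{\partial_\eta\log\phi_2}{\partial_\eta\log\phi_1}=-(1+d\eta_0^{d-1})\notin\mathbb R .
\]
By the inverse function theorem, ii) holds for all small $h$ and all $\la$ in a fixed neighbourhood of $\la_0$ on which $|\la|>1+c$. There $|\la-\xi/d|>1$, so $(\la,\la-\xi/d)\in\cG$ outside a locally finite union of real algebraic curves. In this neighbourhood we choose discs $M\Subset M_1$, with $\overline{M_1}$ avoiding these curves, and so small that $0.9\rho<\log|\la|<1.1\rho$ on $\overline{M_1}$ for some $\rho>0$.

Take $h=\frac32\rho d^{-n}$ with $n\ge1$. On $A$ we have $d^{n-1}\log|w|<0.9\rho$ and $d^n\log|w|>1.1\rho$, which gives i).

If iii) failed for arbitrarily large $n$, a limit of the corresponding functions would have both $|\phi_i|\le1$ on $M_1$, with equality at an interior point. Then $\phi_1$ and $\phi_2$ would be constant along it. So would be $c\eta^d=\phi_1-\phi_2$, hence $\eta$, and finally $\la=\phi_1+c\eta$. This is absurd.
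\end{proof}

We also fix $r_1$ such that $|\phi_1|,|\phi_2|>e^{2h}$ when $|\eta|\ge r_1-1$ and $\la\in\overline{M_1}$. Until the end of Step 5, the parameter $\la$ ranges over $M_1$.

\medskip
{\it Step 2: Construction of the family.}

The family depends on two positive constants. We first take $\ep$ small, and then $\delta$ small in terms of $\ep$. Constants in $O(\cdot)$ are independent of $\ep$, $\delta$, $\la$ and of the number of iterates. The letter $K$ stands for finitely many constants which may depend on $\ep$, but not on $\delta$, $\la$ or the number of iterates. We may thus always assume that $K\delta\le\ep^{10d}$.

Put $\sigma:=c\ep/\la^{d-1}$, so that $|\sigma|\asymp\ep$, and
\[
g_0(w):=w^d+\sigma^{d-1}w,\qquad g_1(w):=\la+\frac{w(w^{d-1}-\la^{d-1})}{\ep},\qquad g_j(w):=\frac{w^d+\la^d}{\ep}
\]
for $2\le j\le d-1$. Observe that
\begin{equation}\label{Mult}
g_0'(0)=\sigma^{d-1},\qquad g_1(0)=g_1(\la)=\la,\qquad g_1'(0)=-c/\sigma,\qquad g_1'(\la)=1/\sigma .
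\end{equation}
Let $\Theta,a,b$ be the polynomials in $z$ of degree less than $d$ such that
\[
\frac{w^d+a(j)w+b(j)}{\Theta(j)}=g_j(w),\qquad 0\le j\le d-1 .
\]
Thus $\Theta(0)=1$ and $\Theta(j)=\ep$ for $j\ge1$, and $\Theta$ does not depend on $\la$. We define $f_\la(z,w):=(P(z),q_z(w))$ by
\[
P(z):=z+\frac{\prod_{j=0}^{d-1}(z-j)}{\delta\,\Theta(z)},\qquad
q_z(w):=\frac{w^d+a(z)w+b(z)}{\Theta(z)}+\tau\,(P(z)-z),
\]
where $\tau=\tau(\la)$ is chosen below. Over the common denominator $\Theta$, both numerators have total degree $d$. The first one is prime to $\Theta$, and the second one is monic in $w$. Hence $f_\la$ is an endomorphism of $\P^2$ of degree $d$, which preserves the pencil of vertical lines. Its critical set consists of the vertical lines over the critical points of $P$, and of the curve $dw^{d-1}+a(z)=0$. The map $P$ does not depend on $\la$.

Let $\Delta:=\{|z|<d\}$. For $z'\in2\Delta$, the equation $P(z)=z'$ reads $\prod(z-j)=\delta\Theta(z)(z'-z)$. Its $d$ roots $P_j^{-1}(z')$ lie within $K\delta$ of the integers $j$. The branches $P_j^{-1}$ are therefore $K\delta$-Lipschitz on $\Delta$, they fix $j$, and their images $\Delta_j:=P_j^{-1}(\Delta)$ are disjoint and relatively compact in $\Delta$. It follows that $P$ has no critical value in $\Delta$, that an orbit which leaves $\Delta$ never returns, and that $\Sigma:=\bigcap_nP^{-n}(\Delta)$ is a Cantor set.

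The \emph{itinerary} of $z\in\Delta$ is the word formed by the indices of the successive $\Delta_j$ visited by its orbit. It is infinite exactly when $z\in\Sigma$. For $z\in\Delta_j$ we have
\begin{equation}\label{Loc}
q_z(w)=g_j(w)+(z-j)E_j(z,w)+\tau\,(P(z)-z),
\end{equation}
where $E_j$ is a polynomial in $w$ of degree at most $d$, with coefficients bounded by $K$.

\begin{lemma}\label{L2}
There are $\tau\in\C$ and a holomorphic function $\varphi$ on $\Delta$, both holomorphic in $\la$ and bounded by $K\delta$, such that $\varphi(0)=\varphi(1)=0$ and $q_z(\varphi(z))=\varphi(P(z))$ for $z\in\Delta_0$.
\end{lemma}

\begin{proof}
Consider the holomorphic functions $\varphi$ on $\Delta$ with $\|\varphi\|_\infty\le1$ and $\varphi(0)=\varphi(1)=0$. Writing $z':=P_0^{-1}(z)$, set
\[
S\varphi(z):=g_0(\varphi(z'))+z'E_0(z',\varphi(z')),\qquad T\varphi(z):=S\varphi(z)+\tau(\varphi)\,(z-z'),
\]
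where $\tau(\varphi):=-S\varphi(1)/(1-P_0^{-1}(1))$. Then $T\varphi(0)=T\varphi(1)=0$. Since $|z'|\le K\delta$, the Schwarz lemma gives $\|T\varphi\|_\infty\le K\delta$, $|\tau(\varphi)|\le K\delta$ and $\|T\varphi-T\varphi'\|_\infty\le K\delta\|\varphi-\varphi'\|_\infty$. The fixed point of $T$ has the required properties. It is holomorphic in $\la$, being the uniform limit of the $T^n(0)$.
\end{proof}

This fixes $\tau$, and hence the family.

\medskip
{\it Step 3: Orbits passing near the saddle.}

We write $(z_i,w_i)$ for the orbit of a point $(z_0,w_0)\in\Delta\times\C$. The point is said to be \emph{lost} if $|w_i|\notin[\frac12,1]$ whenever $z_i\in\Delta$ and if, in case $z_0\in\Sigma$, we also have $w_i\to\infty$.

By \eqref{Loc} there is $r_0>1$, independent of $\ep$ and $\delta$, such that $|q_z(w)|\ge2|w|$ for $|w|\ge r_0$ and $z\in\bigcup\Delta_j$. Points with $|w_0|\ge r_0$ are thus lost.

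Now let $\ep\to0$. Uniformly on compact subsets of $\cG$, the maps $q_z$ tend to $w^d$ for $z\in\Delta_0$, and to $\infty$ for $z\in\Delta_j$ with $j\ge1$. A compact subset of $\cG$ is sent into $\{|w|>r_0\}$ by some iterate of $w\mapsto w^d$, and stays in $\cG$ meanwhile. So, when $(\la,w_0)$ lies in a given compact subset of $\cG$ and $\ep$ is small, $(z_0,w_0)$ is lost. By Lemma \ref{L1} i), we may therefore assume that
\begin{equation}\label{Lost}
(z_0,w_0)\text{ is lost if }w_0\in A,\text{ or }w_0=\la^d+O(\ep),\text{ or }w_0=\la-\xi/d+O(\ep).
\end{equation}

\begin{lemma}\label{L3}
Let $N\in\{3,d\}$ and $w_0=\varphi(z_0)+\sigma^Nx$, where $x$ lies in a fixed bounded set. If $z_0=0$, then $w_i=O(\ep^2)$ for all $i$. If $z_0\ne0$, let $n$ be the number of initial zeros of its itinerary, and put $m:=(d-1)n+N$.
\begin{itemize}
\item[i)] We have $w_i=O(\ep^2)$ for $i\le n$. If the itinerary begins with $0^n1^l$, where $1\le l\le m$, then
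\[
w_{n+l}=\la-c\,\sigma^{m-l}x\,\big(1+O(\ep^{N-1}+\ep^{m-l+1})\big)+O(K\delta).
\]
\item[ii)] If the itinerary does not begin with $0^n1^m$, the point is lost.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(z_i,w_i^*)$ be the orbit of $(z_0,\varphi(z_0))$. Put $\beta_i:=|z_i|$ for $i<n$, and $\beta_i:=|z_i-1|$ for $n\le i<n+l$. The Lipschitz bound on the $P_j^{-1}$ gives $\sum\beta_i\le K\delta$.

By Lemma \ref{L2}, for $i\le n$ we have $w_i^*=\varphi(z_i)$, and so $|w_i^*|\le\beta_i$. Suppose that $n\le i<n+l$ and that $w_i^*$ is within $\beta_i$ of $0$ or of $\la$. Since $\beta_i\le K\delta|z_{i+1}-1|$, formulas \eqref{Mult} and \eqref{Loc} give
\[
|w_{i+1}^*-\la|\le K\beta_i+|\tau|\,|z_{i+1}-z_i|\le K\delta\,|z_{i+1}-1|\le|z_{i+1}-1| .
\]
By induction, $|w_i^*-\la|\le\beta_i$ for $n<i<n+l$, and $w_{n+l}^*=\la+O(K\delta)$.

Set $e_i:=w_i-w_i^*$, so that $e_0=\sigma^Nx$. As long as the $e_i$ stay bounded, \eqref{Mult} and \eqref{Loc} yield
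\begin{align*}
e_{i+1}&=\sigma^{d-1}e_i\,\big(1+O(|e_i/\sigma|^{d-1}+K\beta_i)\big)&&(0\le i<n),\\
e_{n+1}&=-c\,\sigma^{-1}e_n\,\big(1+O(|e_n|+K\beta_n)\big),\\
e_{i+1}&=\sigma^{-1}e_i\,\big(1+O(|e_i|+K\beta_i)\big)&&(n<i<n+l).
\end{align*}
We claim that $|e_i|\le2|\sigma^{(d-1)i+N}x|$ for $i\le n$, and that $|e_{n+j}|\le2|\sigma^{m-j}x|$ for $1\le j\le l$. Indeed, if these bounds hold up to some index, the relative errors made so far are dominated by geometric series and by $K\sum\beta_i$. Their sum is $O(\ep^{N-1}+\ep^{m-l+1})=O(\ep)$, so the bound holds at the next index. Multiplying the above equalities now gives i). The first of them also covers the case $z_0=0$.

For ii), let $l<m$ be maximal such that the itinerary begins with $0^n1^l$. Up to time $n+l$, each $w_i$ is $O(\ep^2)$ or $\la+O(\ep)$. If the itinerary stops there, the orbit leaves $\Delta$. If the next symbol is some $j\ge2$, then $|w_{n+l+1}|\asymp1/\ep$. If it is $0$, then $l\ge1$ and $w_{n+l+1}=\la^d+O(\ep)$. In all cases the point is lost.
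\end{proof}

We introduce the words
\[
\mathsf U_n:=0^n1^{(d-1)n+1},\qquad \mathsf V_n:=0^n1^{(d-1)n+3}\qquad(n\ge0).
\]

\begin{lemma}\label{L4}
Let $z_0\ne0$ and $w_0=\sigma\eta$, where $\eta$ lies in a fixed bounded set. If the itinerary of $z_0$ begins with no word $\mathsf U_n$, the point is lost. If it begins with $\mathsf U_n$, of length $s$, then $|w_j|\notin[\frac12,1]$ for $j<s$, and
\[
w_s=\phi_1(\la,\eta)+O(\ep)\ \text{ if }n=0,\qquad w_s=\phi_2(\la,\eta)+O(\ep)\ \text{ if }n\ge1 .
\]
\end{lemma}

\begin{proof}
If the itinerary is empty, the orbit leaves $\Delta$ at once. If $z_0\in\Delta_j$ with $j\ge2$, then $|w_1|\asymp1/\ep$. If $z_0\in\Delta_1$, then $w_1=\la-c\eta+O(\ep)$. If $z_0\in\Delta_0$, then $w_1=\varphi(z_1)+\sigma^dx$ with $x=\eta+\eta^d+O(\ep)$, and we apply Lemma \ref{L3} to $(z_1,w_1)$ with $N=d$.
\end{proof}

{\it Step 4: The post-critical set and the Julia set.}

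A post-critical point above $\Delta$ comes from a critical point $(z_0,w_0)$ with $z_0\in\Delta_j$ and $dw_0^{d-1}+a(z_0)=0$. If $j\ge1$, then $|w_1|\asymp1/\ep$, because the critical values of $g_j$ have this size. So $(z_1,w_1)$ is lost. If $j=0$, then $w_0=\sigma\eta$ with $\eta=\xi+O(K\delta)$. Lemma \ref{L4} and \eqref{Lost} show that the point is lost when $z_0\ne0$. When $z_0=0$, all the $w_i$ are $O(\ep)$. Consequently the post-critical set misses $M_1\times V$, where
\[
V:=\Delta\times\{\tfrac12<|w|<1\}.
\]

The bidisc $\Delta\times\{|w|<r_0\}$ contains $V$ and is backward invariant. By the equidistribution of preimages, $J_\la\subset\Sigma\times\{|w|\le r_0\}$. In particular $J_\la$ contains no lost point, and thus no critical point outside the line
\[
\ell:=\{z=0\}.
\]
By Lemma \ref{L4} and \eqref{Lost}, all the points of $(\Delta\setminus\{0\})\times\C$ close to a critical point $(0,\sigma\xi)$ are lost. Since $\mu_\la(\ell)=0$, the points $(0,\sigma\xi)$ are not in $J_\la$ either. This proves assertion i) of Lemma \ref{KeyB}. Assertion iii) holds because $\Sigma$ is totally disconnected.

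Let $j\in\{0,1\}$. Pulling back a point of $J_\la$ repeatedly along $P_j^{-1}$, we see that $J_\la$ meets the line $\{z=j\}$. The intersection is closed, backward invariant under $g_j$, and contains no critical point, hence no exceptional point, of $g_j$. It therefore contains the Julia set $J(g_j)$:
\begin{equation}\label{Fib}
\{j\}\times J(g_j)\subset J_\la\qquad(j=0,1).
\end{equation}

In particular, the repelling fixed point $\gamma_*(\la):=(1,\la)$ lies in $J_\la$, and so is not post-critical. Its iterated preimages are then given by a set $\cK^0$ of holomorphic maps on $M_1$, whose values at $\la$ are dense in $J_\la$. These maps are uniformly bounded, so the closure $\cK$ of $\cK^0$ is compact. This is assertion ii). The first coordinate of an element of $\cK^0$ is constant, and its $P$-orbit never lands on $0$.

\medskip
{\it Step 5: Two graphs cross at each parameter.}

We first choose a coordinate on a small part of $\ell$. For bounded $x$ we have $g_1(\la-c\sigma x)=\la-cx+O(\ep)$. By Rouch\'e's theorem, for $|\eta|<r_1+1$ the equation
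\[
g_1(\la-c\sigma x)=\sigma\eta
\]
has a unique solution $x(\la,\eta)=\la/c+O(\ep)$. It is holomorphic in $(\la,\eta)$ and injective in $\eta$. We set $\Psi_\la(\eta):=\sigma^3x(\la,\eta)$.

\begin{lemma}\label{L5}
Let $z_0\in\Sigma$ and $w_0=\Psi_\la(\eta)$, with $|\eta|\le r_1$.
\begin{itemize}
\item[i)] If the itinerary of $z_0$ begins with a word $\mathsf V_n\mathsf U_{n'}$, of length $s$, then $w_s=\phi_i(\la,\eta)+O(\ep)$, where $i=1$ if $n'=0$, and $i=2$ otherwise.
\item[ii)] If $(z_0,w_0)\in J_\la$ and no $z_j$ equals $0$, then the itinerary begins with such a word.
\end{itemize}
\end{lemma}

\begin{proof}
Write $x=x(\la,\eta)$. Since $|\varphi|\le K\delta$, we have $w_0=\varphi(z_0)+\sigma^3(x+O(\ep^2))$. We apply Lemma \ref{L3} with $N=3$. For $z_0\ne0$, either the point is lost, or its itinerary begins with $\mathsf V_n=0^n1^m$. In the latter case, the choice $l=m-1$ gives $w_{n+m-1}=\la-c\sigma x+O(\ep^3)$. As $g_1'=O(1/\ep)$ on bounded sets,
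\[
w_{n+m}=g_1(\la-c\sigma x)+O(\ep^2)=\sigma\,(\eta+O(\ep)).
\]
Both assertions now follow from Lemma \ref{L4}, applied to $(z_{n+m},w_{n+m})$.
\end{proof}

For $i=1,2$, let $\cK_i$ be the compact set of holomorphic functions $\eta:M_1\to\{|\eta|\le r_1-1\}$ such that $\la\mapsto(0,\Psi_\la(\eta(\la)))$ belongs to $\cK$ and
\[
\log|\phi_i(\la,\eta(\la))|\le0.9h\quad\text{on }M_1 .
\]
Fix $\la_1\in M$. Write $Q:=Q_{\la_1}$, and use $t_i:=\log|\phi_i(\la_1,\cdot)|$ as coordinates to identify $Q$ with the square $[-h,h]^2$. Set
\[
X:=\{\eta\in Q:(0,\Psi_{\la_1}(\eta))\in J_{\la_1}\},\qquad X_i:=Q\cap\{\eta(\la_1):\eta\in\cK_i\}.
\]

\begin{lemma}\label{L6}
We have $X=X_1\cup X_2$. Moreover, every path in $Q$ which joins $\{t_i=h\}$ to $\{t_i=-h/2\}$ meets $X$.
\end{lemma}

\begin{proof}
Clearly $X_i\subset X$. Let $\eta^*\in X$, and choose $\gamma_j=(z^j,w^j)\in\cK^0$ such that $\gamma_j(\la_1)$ tends to $(0,\Psi_{\la_1}(\eta^*))$. For large $j$ we have $w^j(\la_1)=\Psi_{\la_1}(\eta^j)$, with $\eta^j\to\eta^*$. By Lemma \ref{L5} ii), the itinerary of $z^j$ begins with a word $\mathsf V_n\mathsf U_{n'}$, of some length $s_j$. After extraction, the associated index $i\in\{1,2\}$ does not depend on $j$.

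Let $u_j(\la)$ be the second coordinate of $\cF^{s_j}\gamma_j(\la)$. By \eqref{Lost}, the function $u_j$ omits the annulus $A$. By Lemma \ref{L5} i), we have $\log|u_j(\la_1)|<1.1h$ for large $j$. Hence $\log|u_j|<0.8h$ on all of $M_1$.

Consider the set of $\la\in M_1$ for which $w^j(\la)=\Psi_\la(\eta^j(\la))$ for some $\eta^j(\la)$ of modulus at most $r_1$. It is closed and contains $\la_1$. The itinerary does not depend on $\la$, so on this set Lemma \ref{L5} i) gives $\log|\phi_i(\la,\eta^j(\la))|\le0.9h$. This forces $|\eta^j(\la)|<r_1-1$. The set is therefore open, and equals $M_1$. Any limit of the functions $\eta^j$ belongs to $\cK_i$ and takes the value $\eta^*$ at $\la_1$. So $\eta^*\in X_i$.

Now consider a path as in the statement. Let $z^n\in\Sigma$ have itinerary $\mathsf V_n\mathsf U_{i-1}000\dots$, and let $s$ be the length of $\mathsf V_n\mathsf U_{i-1}$. By Lemma \ref{L5} i), the map $\eta\mapsto f_{\la_1}^s(z^n,\Psi_{\la_1}(\eta))$ sends our path to a path in $\ell$ which joins $\{|w|>e^{h/2}\}$ to $\{|w|<e^{-h/4}\}$. For small $\ep$, these two sets lie in the basins of $\infty$ and of $0$ for $g_0$. The image path thus meets $J(g_0)$. By \eqref{Fib} and total invariance, $(z^n,\Psi_{\la_1}(\eta_n))\in J_{\la_1}$ for some point $\eta_n$ of the original path. Since $z^n\to0$, any cluster value of $(\eta_n)$ lies in $X$.
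\end{proof}

We can now prove assertion iv). The compact set $X_i$ lies in $\{t_i\le0.9h\}$, so the corner $(h,h)$ is not in $X$. Let $\Omega$ be its connected component in $Q\setminus X$, and let $Y\subset X$ be the boundary of $\Omega$ in $Q$. By Lemma \ref{L6}, we have $\Omega\subset\{t_1>-h/2,\ t_2>-h/2\}$. Hence $Y$ separates $(h,h)$ from $(-h,-h)$.

The closed set $Y\cap X_1$ does not separate these two corners, because it misses the sides $\{t_1=h\}$ and $\{t_2=-h\}$. Likewise $Y\cap X_2$ does not separate them. In a square, if neither of two disjoint closed sets separates two given points, then their union does not either. This is the Phragm\'en--Brouwer property \cite[Chapter II]{Wi}. Therefore $Y\cap X_1\cap X_2$ contains a point $\eta^*$.

We have $\eta^*=\eta_1(\la_1)=\eta_2(\la_1)$ with $\eta_i\in\cK_i$, and Lemma \ref{L1} iii) shows that $\eta_1\ne\eta_2$. So two distinct elements of $\cK$ pass through $(0,\Psi_{\la_1}(\eta^*))$. Since $\eta^*\in\overline\Omega$, this point lies on the boundary of $J_{\la_1}\cap\ell$ in $\ell$. Restricting the family to $M$, we obtain Lemma \ref{KeyB} for $k=2$.

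\medskip
{\it Higher dimensions.}

For $k\ge3$ we add coordinates $y=(y_1,\dots,y_{k-2})$, and set
\[
\hat f_\la(z,w,y):=\big(P(z),\,q_z(w),\,y_1^d/\Theta(z),\dots,y_{k-2}^d/\Theta(z)\big).
\]
This is an endomorphism of $\P^k$ of degree $d$. In our chart, a critical or post-critical point of $\hat f_\la$ either lies above such a point of $f_\la$, or has some $y_l=0$.

The function $\varrho(z):=\prod_{i\ge0}|\Theta(P^i(z))|^{d^{-i-1}}$ is continuous and positive on $\Sigma$. It satisfies $\varrho(P(z))=\varrho(z)^d/|\Theta(z)|$, $\varrho(0)=1$ and $\varrho(1)=\ep^c$. The point $\hat\gamma_*(\la):=(1,\la,\ep^c,\dots,\ep^c)$ is fixed, repelling and not post-critical. Its preimages of order $n$ are the points $(z,w,y)$ where $(z,w)\in f_\la^{-n}(1,\la)$, and where each $y_l$ ranges over $d^n$ equally spaced points, independent of $\la$, of the circle of radius $\varrho(z)$. By equidistribution, the Julia set of $\hat f_\la$ is
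\[
\{(z,w,y):(z,w)\in J_\la,\ |y_1|=\dots=|y_{k-2}|=\varrho(z)\}.
\]
For the same reason, the closure of the set of iterated preimages of $\hat\gamma_*$ consists of the maps $(\gamma,y)$, where $\gamma=(z,w)\in\cK$ and $y$ is constant with $|y_l|=\varrho(z)$.

Along any holomorphic graph in these Julia sets, $z$ is constant. Hence so is each $|y_l|$, and then $y$ itself. The four assertions of Lemma \ref{KeyB} thus pass from $f$ to $\hat f$, with the open set $V\times(\C^*)^{k-2}$ and the line $\{z=0,\ y_1=\dots=y_{k-2}=1\}$. \qed

\end{document}
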